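# Global nonlinear stability of Minkowski space for the Einstein–Boltzmann system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Minkowski space is future globally stable as a solution of the massive Einstein–Boltzmann system. No symmetry or compact support is assumed. The cross section need only be measurable and satisfy a size bound that admits hard spheres, Israel particles and a range of soft potentials. The solutions are future causally geodesically complete, and the energy–momentum tensor decays at the free-transport rate $(1+t+r)^{-3}$.

## 1. Introduction

### 1.1 The result

Let $m=\mathrm{diag}(-1,1,1,1)$. Let $\mathbb H=\{v: m(v,v)=-1,\ v^0>0\}\cong\mathbb R^3$, with invariant measure $d\mu=dv/v^0$. For $v,u\in\mathbb H$ and a unit vector $\omega\perp v+u$, put
$$s=-m(v+u,v+u),\quad \ell=\sqrt{s-4},\quad v',u'=\tfrac12(v+u\pm\ell\omega),\quad \cos\theta=m(\omega,v-u)/\ell .$$
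The collision operator $\mathcal C=\mathcal C^+-\mathcal C^-$ is
$$\mathcal C(f_1,f_2)(v)=\iint \ell\sqrt s\,\sigma(\ell,\theta)\,[f_1(v')f_2(u')-f_1(v)f_2(u)]\,d\omega\,d\mu(u).$$
We assume that $\sigma$ is measurable and
$$0\le\sigma\le C_\sigma(1+\ell^{-2}).\tag{1.1}$$
This includes hard spheres ($\sigma$ constant), Israel particles ($\sigma=\sigma_0(\theta)/(\ell s)$) and $\sigma=\ell^{-b}\sigma_0(\theta)$ for $0\le b\le2$, with $\sigma_0$ bounded.

Given a metric $g$ with orthonormal frame $e_a$, write momenta as $p=v^ae_a$. Let $\mathbf X$ be the generator of the geodesic flow. The Einstein–Boltzmann system is
$$\mathrm{Ric}-\tfrac12Rg=T,\qquad T^{\mu\nu}=\int fp^\mu p^\nu d\mu,\qquad \mathbf Xf=\mathcal C(f,f).\tag{1.2}$$

Fix $0<\gamma\le1/2$ and a smooth $\chi$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. We consider data $(\bar g,\bar k,f_0)$ on $\mathbb R^3$ that solve the constraint equations, with $f_0\ge0$ and
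$$\bar g_{ij}=(1+\chi(r)M/r)\delta_{ij}+\bar h_{ij},\qquad \bar h\to0\text{ as }r=|x|\to\infty .$$
The function $f_0(x,v)$ refers to the frame formed by the unit normal and $\bar g^{-1/2}$. We assume that for every $n$ the following quantity is finite:
$$\mathcal I_n=|M|+\sum_{|\alpha|\le n}\Big(\|(1+r)^{\frac12+\gamma+|\alpha|}\nabla^\alpha(\nabla\bar h,\bar k)\|_{L^2}+\|(1+r+|v|)^n\partial_{x,v}^\alpha f_0\|_{L^2}\Big).$$
Let $Z$ denote any translation, any Lorentz generator, or the scaling $S=x^\mu\partial_\mu$.

**Theorem.** *There is an absolute integer $n_0$ with the following property. For every $\delta>0$ there is $\varepsilon_0(\gamma,\delta,C_\sigma)>0$ such that, if $\mathcal I_{n_0}\le\varepsilon^2\le\varepsilon_0^2$, then (1.2) has a smooth solution with these data on $[0,\infty)\times\mathbb R^3$, in wave coordinates. It is unique in the class of §4, has $f\ge0$, and is future causally geodesically complete. For $|I|\le14$,*
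$$|Z^I(g-m)|+(1+|t-r|)\,|\partial Z^Ig|\le \frac{C\varepsilon}{(1+t+r)^{1-\delta}},\qquad |Z^IT|\le \frac{C\varepsilon^2}{(1+t+r)^{3}}.$$

Nontrivial data exist. For example, take a small Schwartz function $f_0\ge0$ that is even in $v$. Set $\bar k=0$ and $\bar g_{ij}=\varphi^4\delta_{ij}$, and solve $-4\Delta\varphi=\varphi^5\int f_0v^0dv$, $\varphi\to1$, by contraction.

### 1.2 Previous results

Stability of Minkowski space in vacuum is due to Christodoulou–Klainerman [CK], and in wave coordinates to Lindblad–Rodnianski [LR]. For massive collisionless matter it is due to Lindblad–Taylor [LT], Fajman–Joudioux–Smulevici [FJS2] and Wang [W].

Much less was known with collisions.

- Bancel and Choquet-Bruhat [BC] proved local existence under strong assumptions on the kernel. Lee and Rendall [LeR] proved positivity for a class of kernels, and posed the extension of the Cauchy theory to physically motivated kernels as a challenge.
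- Global results for the coupled system assume spatial homogeneity. See Lee–Nungesser [LN] and, most recently, Lee–Lee–Nungesser [LLN].
- Strain, Taylor and Velozo Ruiz [STV] proved global stability without symmetry for the massless Boltzmann equation on fixed FLRW backgrounds.
- Cao and Li [CL] proved stability of vacuum for the Vlasov–Maxwell–Boltzmann system in flat spacetime.

To our knowledge, the theorem is the first global existence result for the Einstein–Boltzmann system without symmetry. We do not treat cross sections that grow with $\ell$ or lack angular cutoff.

### 1.3 Method

The starting point is the key idea of [CL]: Lorentz generators obey a Leibniz rule on $\mathcal C$. It was used for homogeneous spacetimes in [LLN]. In an orthonormal frame, $\mathcal C$ does not involve the metric, and the gravitational force is a combination of Lorentz generators. We can therefore differentiate (1.2) without differentiating $\sigma$.

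The solution-adapted vector fields of [LT, FJS2] have momentum-dependent coefficients and do not obey this rule. We use only fields that do, and accept a small power loss in time (§6). The conservation law for $T$ removes the loss below top order (§7). Recovering sharp decay of averages from lossy kinetic estimates is in the spirit of Bigorgne [B]. At top order, we pair the conservation law with the dilation identity for the wave equation and gain nearly $t^{-1/4}$ (§8).

The treatment of the purely gravitational terms in §5 and §9 follows [LR, LT].

## 2. Preliminaries

Put
$$\langle t\rangle=1+t,\qquad \tau=1+t+r,\qquad q=r-t,\qquad \rho=1+|q| .$$
For vectors, $\langle x\rangle=(1+|x|^2)^{1/2}$. Write $|\phi|_k=\sum_{|I|\le k}|Z^I\phi|$.

Let $L,\underline L=\partial_t\pm\partial_r$. Let $\mathcal T$ consist of $L$ and an orthonormal basis tangent to the spheres, and let $\mathcal U=\mathcal T\cup\{\underline L\}$. Derivatives along $\mathcal T$ are denoted $\bar\partial$. For a 2-tensor $\pi$, seminorms such as $|\pi|_{L\mathcal T}$ and $|\partial\pi|_{\mathcal{TU}}$ sum the indicated components of $\pi$ and $\partial_\mu\pi$. Indices are moved with $m$, except on $g$ and $T$.

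We use the standard inequalities
$$\begin{gathered}\tau|\bar\partial\phi|\lesssim|\phi|_1,\qquad \rho^j|\partial^j\phi|\lesssim|\phi|_j,\qquad |\partial_\mu\phi+\tfrac12L_\mu\underline L\phi|\lesssim|\bar\partial\phi|,\\ |\pi^{\alpha\beta}\partial_\alpha\partial_\beta\phi-\tfrac14\pi_{LL}\underline L^2\phi|\lesssim|\pi||\bar\partial\partial\phi|.\end{gathered}\tag{2.1}$$

Let $w(q)=1+\rho^{1+2\gamma}$ for $q>0$ and $w(q)=1+\rho^{-1/2}$ for $q\le0$. Then $\rho^{-3/2}w\lesssim w'\lesssim w/\rho$. For $\phi$ vanishing at spatial infinity, we have the weighted Klainerman–Sobolev and Hardy inequalities [LR]:
$$\tau(\rho w)^{1/2}|\phi|\lesssim\|w^{1/2}|\phi|_3\|_{L^2},\qquad \|w^{1/2}\phi/\rho\|_{L^2}\lesssim\|w^{1/2}\partial\phi\|_{L^2}.\tag{2.2}$$

**Wave coordinates.** Write $g=m+h$, $g^{-1}=m^{-1}+H$ and $\tilde\Box=g^{\alpha\beta}\partial_\alpha\partial_\beta$. When its argument is a monomial in $h$ and $\partial h$, the symbol $O(\cdot)$ denotes a sum of such monomials, with coefficients smooth in $h$ and polynomial in $\hat v=v/v^0$. Such expressions may be differentiated. For example, $H=-h+O(h^2)$.

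By [LR], the gauge condition reads $\partial^\mu(h_{\mu\nu}-\frac12m_{\mu\nu}\mathrm{tr}_mh)=O(h\partial h)$. The reduced equations are
$$\tilde\Box h=\Phi+\hat T,\qquad \hat T=-2T+g\,\mathrm{tr}_gT,\tag{2.3}$$
where $\Phi_{\mu\nu}=P(\partial_\mu h,\partial_\nu h)+\mathcal N_{\mu\nu}(\partial h,\partial h)+O(h\,\partial h\,\partial h)$. The bilinear forms $P$ and $\mathcal N$ have constant coefficients, are Lorentz covariant, and satisfy
$$\begin{aligned}|P(\pi,\pi')|&\lesssim|\pi|_{\mathcal{TU}}|\pi'|_{\mathcal{TU}}+|\pi|_{LL}|\pi'|+|\pi||\pi'|_{LL},\\ |\mathcal N(\partial\pi,\partial\pi')|&\lesssim|\bar\partial\pi||\partial\pi'|+|\partial\pi||\bar\partial\pi'|.\end{aligned}\tag{2.4}$$

Split $h=h^0+h^1$, with $h^0_{\mu\nu}=\chi(r/\langle t\rangle)Mr^{-1}\delta_{\mu\nu}$. Then $|\partial^jZ^Ih^0|\lesssim|M|\tau^{-1-j}$, and $\Box h^0=0$ for $r\ge\langle t\rangle/2$.

Let $\mathcal L_Z$ be the Lie derivative for $Z\ne S$, and let $\mathcal L_S=S$ act componentwise. Put $\vartheta_S=1$, and $\vartheta=0$ for every other field. Set $\hat{\mathcal L}_Z=\mathcal L_Z+2\vartheta_Z$, $h_I=\mathcal L^Ih$ (likewise $h^1_I,H_I$) and $\hat T_I=\hat{\mathcal L}^I\hat T$.

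Below, $(J,J')$ runs over splittings of $I$ into complementary subsequences. By covariance, $\hat{\mathcal L}^I P(\partial h,\partial h)=\sum P(\partial h_J,\partial h_{J'})$, and likewise for $\mathcal N$. Also
$$\tilde\Box h^1_I=G_I+\hat T_I,\qquad G_I=\hat{\mathcal L}^I(\Phi-\tilde\Box h^0)-\sum_{J\ne\emptyset}H_J^{\alpha\beta}\partial_\alpha\partial_\beta h^1_{J'}.\tag{2.5}$$
The same equation holds for $h_I$, without the $h^0$ term. Commuting the gauge condition, contracting with $\mathcal T$ and using (2.1) gives
$$|\partial h_I|_{L\mathcal T}\lesssim|\bar\partial h_I|+|O(h\partial h)|_{|I|}.\tag{2.6}$$

**The transport operator.** We use the orthonormal frame $(e^\mu_a)=(m^{-1}g)^{-1/2}$. It satisfies
$$e_a^\mu=\delta_a^\mu-\tfrac12h_a{}^\mu+O(h^2),\qquad g(e_b,\nabla_{e_a}e_c)=\tfrac12(\partial_ch_{ab}-\partial_bh_{ac})+O(h\partial h).$$
With the boosts $K_i=v^0\partial_{v^i}$, the Boltzmann equation becomes $Df=Q(f,f)$, where $Q=\mathcal C/v^0$ and
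$$D=\mathbf X/v^0=(\hat v^\mu+E^\mu)\partial_\mu+F^iK_i .$$
Here $E=E[h]+O(h^2)$ and $F=F[h]+O(h\partial h)$, with
$$E^\mu[\pi]=-\tfrac12\hat v^a\pi_a{}^\mu,\qquad F_i[\pi]=\tfrac12\hat v^a\hat v^c(\partial_i\pi_{ac}-\partial_c\pi_{ai}).\tag{2.7}$$

As in [FJS1], lift the Lorentz generators $Z$ to fields $\hat Z$ acting on $x$ and $v$ simultaneously. For example, $\hat\Omega_i=t\partial_i+x_i\partial_t+K_i$. For translations and $S$, put $\hat Z=Z$. The field $\mathbf X_1[\pi]=v^0(E^\mu[\pi]\partial_\mu+F^i[\pi]K_i)$ is built covariantly from $\pi$. Hence
$$[\hat Z,v^\mu\partial_\mu+\mathbf X_1[h]]=\mathbf X_1[\mathcal L_Zh]-\vartheta_Z(v^\mu\partial_\mu+\mathbf X_1[h]).\tag{2.8}$$

## 3. The collision operator

Put $\|f\|_*=\|v^0f\|_{L^2(dv)}$ and $\|f\|=\|v^0f\|_{L^2(dx\,dv)}$. Functions in this section are Schwartz. The measure $d\omega\,d\mu(u)\,d\mu(v)$ is invariant under the exchange $(v,u)\leftrightarrow(v',u')$, and so are $\ell$ and $\theta$ [S].

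**Lemma 1.** *For $0<\ell_0\le1$,*
$$\|Q^\pm(f_1,f_2)\|_*\lesssim\|f_1\|_*\big(\ell_0^{-1}\|v^0f_2\|_{L^1(dv)}+\ell_0^{1/2}\|f_2\|_*\big).$$
*For $Q^+$, the functions on the right may be interchanged.*

*Proof.* By (1.1), the kernel is $\lesssim s(1+\ell^{-1})$. This bound is invariant under $\omega\to-\omega$, which gives the last assertion.

Where $\ell\le\ell_0$, the four energies are comparable, and $\int_{\ell\le\ell_0}\ell^{-2}d\mu(u)\lesssim\ell_0$. Cauchy–Schwarz in $(u,\omega)$ and the exchange symmetry bound this part by $C\ell_0^{1/2}\|f_1\|_*\|f_2\|_*$.

Where $\ell\ge\ell_0$, the kernel is $\lesssim v^0u^0/\ell_0$, which settles $Q^-$. For $Q^+$, use duality and the exchange symmetry. It then suffices to show that $\mathsf A_u\phi(v)=\int\phi(v')d\omega$ has norm $\lesssim u^0$ on $L^2(d\mu/v^0)$. The boost taking $u$ to rest preserves $d\mu$ and changes $v^0$ by a factor of at most $2u^0$ in either direction. So we may take $u$ at rest.

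Now $v'^0=1+\alpha(v^0-1)$, where $\alpha$ is affine in $\omega$ and hence uniformly distributed on $[0,1]$. For fixed $\alpha$, the point $v'$ runs over a circle around the axis of $v$. In polar coordinates, $d\mu/v^0=(|v|/v^0)\,dv^0dS$. Since $\sqrt{y+2}/(y+1)$ decreases in $y=v^0-1$, we have $|v|/v^0\le\alpha^{-1/2}|v'|/v'^0$. By Jensen's inequality and rotation invariance, averaging over the circle has norm at most $\alpha^{-3/4}$. This is integrable in $\alpha$. ∎

**Lemma 2** (chain rule, after [CL]). *Let $Y=Y^\mu(t,x)\partial_\mu+\Gamma$, where $\Gamma$ is zero or a Lorentz generator in $v$. Then*
$$Y\mathcal C^\pm(f_1,f_2)=\mathcal C^\pm(Yf_1,f_2)+\mathcal C^\pm(f_1,Yf_2).$$

*Proof.* The operators do not depend on $(t,x)$. For every proper orthochronous Lorentz transformation $A$, the definition gives $\mathcal C^\pm(f_1\circ A,f_2\circ A)=\mathcal C^\pm(f_1,f_2)\circ A$. Differentiate along one-parameter subgroups, using Lemma 1. ∎

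Let $z^i=x^i-t\hat v^i$ and $W=(v^0)^8+\langle z\rangle$. From $r\le|z|+t|v|/v^0$ we get $t\le2(v^0)^2(\rho+|z|)$ and $q\le|z|$. Thus
$$\tau\lesssim\langle t\rangle W,\qquad \Xi:=\tau/\rho+q_+\lesssim W^2,\qquad \tau\lesssim\langle t\rangle\Xi .\tag{3.1}$$
The map $v\mapsto z$ has Jacobian of modulus $t^3(v^0)^{-5}$. So $\int W^{-5}dv\lesssim\langle t\rangle^{-3}$, and $\int W^{-8}dv\lesssim\tau^{-3}$. By Cauchy–Schwarz,
$$\|v^0f\|_{L^1(dv)}\lesssim\tau^{-3/2}\|W^4f\|_*.\tag{3.2}$$

Put $\mathsf j^{\mu\nu}=x^\mu v^\nu-x^\nu v^\mu$. Then $\mathsf j^{i0}=v^0z^i$ and $|\mathsf j|\lesssim v^0|z|$. Each $\hat Z$ preserves the span of the $v^\mu$ and $\mathsf j^{\mu\nu}$. Consequently $|\hat Z^IW|\lesssim W$.

**Lemma 3.** *For $a\ge0$,*
$$\|W^aQ(f_1,f_2)\|_*\lesssim\tau^{-1/2}\big(\|W^af_1\|_*\|W^{a/2+4}f_2\|_*+\|W^{a/2+4}f_1\|_*\|W^af_2\|_*\big).$$

*Proof.* We prove a variant of the weight inequality of [CL]. Suppose that $u'^0\le v'^0$; the other case is symmetric. The boost taking $u'$ to rest, with speed $c$ along the first axis, acts on the unit ball of velocities by
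$$y\mapsto(1-cy_1)^{-1}(y_1-c,\ y_\perp/u'^0).$$
This map and its inverse have Lipschitz constant $\lesssim(u'^0)^2$, because $|y_\perp|^2\le2(1-cy_1)$ and $1-c\ge\frac12(u'^0)^{-2}$.

In the rest frame of $u'$, conservation of energy shows that $v$ is no faster than $v'$. Hence, in the original frame, $|\hat v-\hat u'|\lesssim(u'^0)^4|\hat v'-\hat u'|$. It follows that $|z(v)|\lesssim(u'^0)^4(|z(v')|+|z(u')|)$. Together with $v^0\le2v'^0$, this yields
$$W(v)\lesssim W(v')W(u')^{1/2}+W(v')^{1/2}W(u').$$
Now apply Lemma 1 with $\ell_0=1/\tau$, and then (3.2). ∎

**Lemma 4.** $\ \tau^{3/2}\|W^af(t,x)\|_*\lesssim\sum_{|J|\le3}\|W^{a+5}\hat Z^Jf(t)\|$.

*Proof.* Let $\phi=\|W^{a+3/2}f\|_*^2$. Invariance of $d\mu$ gives $Z\int(\cdot)\,d\mu=\int\hat Z(\cdot)\,d\mu$. By (2.1) and (3.1),
$$|\partial^3\phi|\lesssim\rho^{-3}|\phi|_3\lesssim\langle t\rangle^{-3}\sum_{|J|\le3}\|W^{a+5}\hat Z^Jf\|_*^2 .$$
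Finally, $\sup_x\phi\le\|\partial_1\partial_2\partial_3\phi\|_{L^1}$ and $\tau^3\|W^af\|_*^2\lesssim\langle t\rangle^3\phi$. ∎

## 4. Local existence

As in [LR, LT], take initial lapse $(1-\chi(r)M/r)^{1/2}$ and zero shift, and determine $\partial_tg_{0\mu}$ from the gauge condition. Then $\partial h^1|_{t=0}$ obeys the same weighted bounds as $(\nabla\bar h,\bar k)$.

Call a smooth solution with these data *regular* if:

- $h^1\to0$ at spatial infinity;
- $\langle x\rangle^{1/2+\gamma+|\alpha|}\partial^\alpha\partial h^1\in C_tL^2_x$ for all $\alpha$;
- $f$ is smooth in $t$ with values in the Schwartz space.

Define
$$\|f\|_{j,a}=\sum_{|\alpha|+|\alpha'|\le j}\|(v^0+\langle x\rangle)^a\nabla_x^\alpha K^{\alpha'}f\|,\qquad X_{j,a}=\|\partial h^1\|_{H^j}+\|f\|_{j,a}.$$

**Proposition 5.** *The reduced system has a unique local regular solution. It has $f\ge0$ and solves (1.2). It continues as long as $\sup|h|$ stays below a fixed small constant and $X_{10,10}$ stays bounded.*

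*Proof.* Let $j\ge9$ and $a\ge2$. Use Lemmas 1 and 2, the inequality $v^0\le v'^0+u'^0$, and Sobolev embedding in $x$. They bound $\|Q^\pm(f_1,f_2)\|_{j,a}$ by a constant times either of
$$\|f_1\|_{j,a}\|f_2\|_{j,2}+\|f_1\|_{j,2}\|f_2\|_{j,a},\qquad \|f_1\|_{j,a}\|f_2\|_{j-1,a}+\|f_1\|_{j-1,a}\|f_2\|_{j,a}.$$
Also $\|\int fv^\mu v^\nu d\mu\|_{H^j}\lesssim\|f\|_{j,2}$.

Divide $D$ by $1+E^0$. In the basis $\partial_\mu,K_i$, its coefficients are smooth in $(h,\hat v)$ and at most linear in $\partial h$. We have $K_i\hat v^j=\delta_{ij}-\hat v^i\hat v^j$ and $[K_i,K_j]=\hat v^iK_j-\hat v^jK_i$. So commuting with $\nabla_x^\alpha K^{\alpha'}$ loses no weight in $v$ and uses at most $j$ derivatives of $\partial h$.

The $L^2$ transport estimate and the usual wave energy estimate therefore give
$$X_{j,a}(t)\le CX_{j,a}(0)+\int_0^tC'(1+X_{j,a})\,dt'.\tag{4.1}$$
Here $C'$ is bounded by a function of $X_{j-1,a}$, and also by a function of $X_{j,2}$.

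Iterate by freezing the coefficients and right side of (2.3), and by solving
$$D_{(n)}f_{n+1}+Q^-(f_{n+1},f_n)=Q^+(f_n,f_n).$$
Integration along characteristics gives $f_{n+1}\ge0$. On a short interval, the same estimates bound the iterates in $X_{10,10}$ and show that their differences contract in $X_{9,10}$. The difference estimate also gives uniqueness.

By (4.1), first in $j$ and then in $a$, every $X_{j,a}$ stays bounded while $X_{10,10}$ does. The weights on $h^1$ propagate by the wave energy estimate with weight $\langle x\rangle^{1+2\gamma+2|\alpha|}$, by induction on $|\alpha|$. Indeed, $T$ is Schwartz, and the terms involving only $h^0$ are $O(r^{-4-|\alpha|})$. Time derivatives are recovered from the equations.

Collisions conserve momentum, so $\nabla_\mu T^{\mu\nu}=\int\mathcal C(f,f)p^\nu d\mu=0$. The Bianchi identity then gives a homogeneous linear wave system for $\Box_gx^\mu$. Its data vanish by the constraints, so the gauge condition propagates. ∎

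## 5. Bootstrap assumptions and pointwise bounds

Fix $N=20$ and $\beta=1/100$. We may assume that $\delta\le\gamma/20$ and that $\delta$ is below a small absolute constant. We choose $\varepsilon$ last. Implicit constants may depend on $\gamma,\delta,C_\sigma$, but not on $\varepsilon$ or $t$. Let $\delta_k=2^{k-N-3}\delta$ and
$$\mathcal E_k(t)^2=\sum_{|I|\le k}\Big(\sup_{t'\le t}\int|\partial h^1_I|^2w\,dx+\int_0^t\!\!\int|\bar\partial h^1_I|^2w'\,dx\,dt'\Big).$$
With the kinetic norm $\mathcal K_N$ defined in (6.5), assume on an interval $[0,t_*)$ that
$$\mathcal E_k\le\varepsilon\langle t\rangle^{\delta_k}\ \ (k\le N),\qquad |T|_{16}\le\varepsilon\tau^{-3},\qquad \mathcal K_N\le\varepsilon\langle t\rangle^{1/3}.\tag{BA}$$
At $t=0$ these hold with $C\varepsilon^2$ in place of $\varepsilon$, provided $n_0$ is large. To see this, eliminate time derivatives using the equations and Lemmas 1 and 2. We shall improve all three bounds.

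Put
$$U_k=\sum_{|I|\le k}\big(|\partial h^1_I|+|h^1_I|/\rho\big),\qquad U=U_N,\qquad \mathcal A=\sum_{|I|\le N}\|(w')^{1/2}\bar\partial h^1_I\|_{L^2}.$$
By (2.2),
$$\|w^{1/2}U_k\|_{L^2}\lesssim\mathcal E_k,\qquad \|w^{1/2}U\|_{L^2}^2+\int_0^t\mathcal A^2dt'\lesssim\varepsilon^2\langle t\rangle^\delta.\tag{5.1}$$
Let $\mathcal W=\{t\ge2,\ |q|\le t^{1/10}\}$. Outside $\mathcal W$ and on its boundary, $\rho\gtrsim\tau^{1/10}$.

**Lemma 6.** *We have $|h|_{16}\lesssim\varepsilon\tau^{-1+\delta/2}$. For $|I|\le14$,*
$$|h_I|+\rho|\partial h_I|+\tau|\bar\partial h_I|+\rho^2|\partial^2h_I|+\rho\tau|\bar\partial\partial h_I|\lesssim\varepsilon\tau^{-1+\delta/2},\tag{5.2}$$
$$|\partial h_I|_{L\mathcal T}+\rho|\partial^2h|_{L\mathcal T}\lesssim\varepsilon\tau^{-2+\delta},\qquad |h_I|_{LL}\lesssim\varepsilon\rho/\tau,\tag{5.3}$$
$$|\partial h|_{\mathcal{TU}}\lesssim\varepsilon/\tau,\qquad |\partial h_I|\lesssim\varepsilon\tau^{-1}\langle t\rangle^{C\varepsilon}.\tag{5.4}$$
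*For $|I|\le N$,*
$$|G_I|\lesssim\varepsilon\tau^{-1+\delta}\rho^{-1}U+\varepsilon^2\tau^{-3+\delta}(1+q_+)^{-1}.\tag{5.5}$$

*Proof.* By (2.2), $|\partial h^1|_{17}\lesssim\varepsilon\tau^{-1+\delta/8}(\rho w)^{-1/2}$. Integrating in $r$ from infinity gives
$$|h^1|_{17}\lesssim\varepsilon\tau^{-1+\delta/8}\rho^{-\gamma}\ \ (q\ge0),\qquad |h^1|_{17}\lesssim\varepsilon\tau^{-1+\delta/8}\rho^{1/2}\ \ (q\le0).\tag{5.6}$$
With (2.1), (2.3) and (BA), we get $|\Box h^1_I|\lesssim\varepsilon\tau^{-2+\delta/4}\rho^{-1}$ for $|I|\le16$.

By Kirchhoff's formula, the data contribute $O(\varepsilon/\tau)$ to $h^1_I$. The fundamental solution is positive, so we may replace the source by its radial majorant. The radial solution formula bounds its contribution by
$$\frac{C\varepsilon}r\int_{|t-r|}^{t+r}\!\int_{-a}^a\frac{db\,da}{(1+a)^{1-\delta/4}(1+|b|)}\lesssim\varepsilon\tau^{-1+\delta/2}.$$
This proves the first claim, and (5.2) follows from (2.1).

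The first bound in (5.3) follows from (2.6) and its analogue for the once-differentiated gauge condition. The second follows from (5.2) outside $\mathcal W$. Inside $\mathcal W$, integrate the first bound in $r$ from $q=t^{1/10}$, where $|h_I|\lesssim\varepsilon/\tau$ by (5.6).

Outside $\mathcal W$, (5.4) also follows from (5.2). Inside, put $\Psi_I=\underline L(rh_I)$ and $V=L-\frac14H_{LL}\underline L$. Then
$$r\partial_\mu h_I=-\tfrac12L_\mu\Psi_I+O(\varepsilon\tau^{-1+\delta}),\qquad |\Psi_I|_{LL}\lesssim\varepsilon\tau^{-1+\delta}.$$
Insert $r\Box\phi=-L\underline L(r\phi)+r^{-1}\Delta_{S^2}\phi$ into the equation for $h_I$. By (2.1), (2.4), (5.2) and (5.3),
$$(V\Psi_I)_{\mu\nu}=-\frac{L_\mu L_\nu}{4r}\sum P(\Psi_J,\Psi_{J'})+O\Big(\frac\varepsilon\tau\sum_{|J|\le|I|}|\Psi_J|\Big)+O(\varepsilon\tau^{-3/2}).$$
The middle term comes from the commutator and is absent when $I=\emptyset$.

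Follow the integral curves of $V$ backwards to $\partial\mathcal W$, where $|\Psi_I|\lesssim\varepsilon$. The null frame is constant along these curves, and the $\mathcal{TU}$ components of $L_\mu L_\nu$ vanish. Hence $|\Psi_\emptyset|_{\mathcal{TU}}\lesssim\varepsilon$. By (2.4), $|P(\Psi_\emptyset,\Psi_I)|\lesssim\varepsilon|\Psi_I|+\varepsilon^2\tau^{-1/2}$.

Let $y_k(t)$ be the supremum of $\sum_{|I|\le k}|\Psi_I|$ over $\mathcal W$ up to time $t$, and let $y_{-1}=0$. We obtain
$$y_k(t)\lesssim\varepsilon+\int_2^t(\varepsilon y_k+y_{k-1}^2)\,\frac{dt'}{t'}.$$
Grönwall's inequality and induction give $y_k\lesssim\varepsilon t^{C_k\varepsilon}$. This proves (5.4).

For (5.5), note that in each product in $G_I$ at most one factor carries more than ten vector fields. Bound the others by (5.2). Then use $\rho|\partial^2h^1_{J'}|\lesssim U_{|J'|+1}$ and the bounds on $h^0$. ∎

## 6. Estimates for the distribution function

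### 6.1 The force

Put
$$\kappa=1-\hat v^ix_i/r\in[0,2],\qquad \Lambda=\kappa/\rho+1/\tau .$$
Then $\hat v=(1-\frac\kappa2)L+\frac\kappa2\underline L+\hat v_\perp$, where $\hat v_\perp$ is angular and $|\hat v_\perp|^2\le2\kappa$. For a symmetric tensor $\pi$, this gives
$$|\hat v^c\partial_c\pi|+|(\partial\pi)(\hat v,\hat v)|\lesssim\kappa|\partial\pi|+|\bar\partial\pi|+|\partial\pi|_{L\mathcal T}.$$
By Lemma 6, the right side is $\lesssim\varepsilon\tau^{-1+\delta}\Lambda$ for $\pi=h$ and $\pi=\mathcal L_Zh$. It gains a factor $\rho^{-1}$ for $\pi=\partial h$.

Since $\sqrt{\kappa/(\rho\tau)}\le\Lambda$, we also have
$$|(\partial h)(\hat v,\cdot)|\lesssim|\partial h|_{\mathcal{TU}}+\sqrt\kappa|\partial h|\lesssim\varepsilon\Lambda,\qquad |h(\hat v,L)|\lesssim|h|_{LL}+\sqrt\kappa|h|\lesssim\varepsilon\rho\Lambda .$$
Every term of $K_jF[h]$ retains one undifferentiated factor $\hat v$. The nonlinear remainders in $E$ and $F$ are bounded directly by (5.2). Therefore
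$$|F|+|F[\mathcal L_Zh]|+\rho|\partial F|\lesssim\varepsilon\tau^{-1+\delta}\Lambda,\qquad |KF|+|\partial E|\lesssim\varepsilon\Lambda,\tag{6.1}$$
$$Dq=-\kappa+O(\varepsilon\rho\Lambda),\quad D\tau=2-\kappa+O(\varepsilon),\quad |D\log v^0|\lesssim\varepsilon\Lambda,\quad |Dz|\lesssim\varepsilon\tau^\delta\Lambda.\tag{6.2}$$
In particular, $|D\log\tau|$ and $|D\log\rho|$ are at most $3\Lambda$.

Following Alinhac's ghost weight method [A], set $\psi=\tau^{-1}\rho^{\operatorname{sgn}q}$. Then $\tau^{-2}\le\psi\le1$ and
$$D\log\psi=-\frac{2-\kappa}\tau-\frac\kappa\rho+O(\varepsilon\Lambda)\le-\frac\Lambda4.\tag{6.3}$$

### 6.2 Commutators

Let $\tilde\chi$ be a smooth function of $r/\langle t\rangle$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put
$$R_i=\partial_i+\xi_i\partial_t,\qquad \xi_i=\tilde\chi\,x_i/\langle t\rangle .$$
Let $\mathcal Y$ consist of the fields $\hat Z$ and $R_i$. Lemma 2 applies to all of them. Assign the weights
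$$\lambda_{R_i}=1,\qquad\lambda_{\partial_\mu}=\delta(\tau/\rho)^\delta,\qquad\lambda_{\hat Z}=\tau^{2\delta}\ \text{ for the other }\hat Z .$$
The *size* of an expression $\sum c^YY$ is $\sum|c^Y|\lambda_Y$. We always eliminate $K_i$ by the identity
$$K_i=\hat\Omega_i+\partial_i-\langle t\rangle R_i-(1-\tilde\chi)x_i\partial_t.\tag{6.4}$$
Its right side has size $\lesssim\tau$, because $\rho\sim\tau$ where $\tilde\chi\ne1$. Finally, put $\mathcal H_k=|h|_k+\rho|\partial h|_k$.

**Lemma 7.** *For $Y\in\mathcal Y$ we have $[\mathbf X,Y]=\vartheta_Y\mathbf X+v^0\sum_{Y'}c_Y^{Y'}Y'$, where, for $|J|\le N-1$,*
$$\sum_{Y'}|c_Y^{Y'}|\lambda_{Y'}\le C_*\delta\Lambda\lambda_Y,\qquad |Y^J(v^0c_Y^{Y'})|\lesssim v^0\Big(\frac1\tau+\frac\tau\rho\mathcal H_{|J|+1}\Big).$$
*The constant $C_*$ is absolute.*

*Proof.* We estimate the size of $\sum c_Y^{Y'}Y'$ in three cases.

*Translations.* The expression is $-(\partial E^\mu)\partial_\mu-(\partial F^i)K_i$. By (6.1), its size is
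$$\lesssim\varepsilon\Lambda\lambda_\partial+\varepsilon\tau^\delta\rho^{-1}\Lambda\lesssim\varepsilon\Lambda\lambda_\partial .$$

*Other fields $\hat Z$.* By (2.8), (5.2) and (6.1), the coefficients of $\partial$ are $O(\varepsilon\tau^{-1+\delta})$ and those of $K$ are $O(\varepsilon\tau^{-1+\delta}\Lambda)$. So the size is $\lesssim\varepsilon\Lambda\tau^{2\delta}$. The coefficients of $K$ also equal $-\hat ZF+O(|F|)$. Hence $|\hat ZF|\lesssim\varepsilon\Lambda$.

*The fields $R_i$.* The expression is
$$(D\xi_i)\partial_t-(R_iE^\mu)\partial_\mu-(R_iF^j)K_j .$$
For $r\le2\langle t\rangle$, we have
$$\hat v^\mu\partial_\mu\xi_i=\frac{\hat v^i-x_i/\langle t\rangle}{\langle t\rangle}=O\big(\tau^{-1}(\sqrt\kappa+\rho/\tau)\big).$$
The same bound holds for $r\geq2\langle t\rangle$, where $\rho\sim\tau$. The remaining coefficients of $\partial$ are $O(\varepsilon\tau^{-2+\delta})$. So the $\partial$ terms have size at most
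$$C\tau^{-1}(\rho\Lambda)^{1/2}\cdot\delta(\tau/\rho)^{1/2}\le C\delta\Lambda,$$
with $C$ absolute.

Next, $|R_iF|\lesssim\varepsilon\Lambda/\tau$. For $r\le2\langle t\rangle$ this follows from (6.4) and the bounds on $\hat ZF$, $\partial F$ and $KF$. Elsewhere it follows from the bound on $\partial F$. So the $K$ terms have size $\lesssim\varepsilon\Lambda$. Taking $\varepsilon$ small in terms of $\delta$ proves the first estimate.

For the second, say that $a(t,x)$ has order $j$ if $|Z^Ia|\lesssim\tau^j$ for all $I$. Each $c_Y^{Y'}$ is a sum of polynomials in $\hat v$, multiplied by one of the following:

- a function of order $-1$;
- a function of order $0$ times $Z^IO(h)$, with $|I|\le1$;
- a function of order $1$ times $Z^IO(\partial h)$, with $|I|\le1$.

On spacetime functions, each $Y$ is a combination of the $Z$ with coefficients of order $0$. By (5.2), $|O(h)|_k+\rho|O(\partial h)|_k\lesssim\mathcal H_k$. The second estimate follows. ∎

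### 6.3 The energy estimate

Let $a_k=500-10k$ and $\tilde W=(v^0)^8+\tau^{-\delta}\langle z\rangle$. For $Y^I=Y_1\cdots Y_k$, put $\lambda_I=\prod_j\lambda_{Y_j}$. Define
$$\Theta_I=\tilde W^{a_{|I|}}\lambda_I^{-1}\psi^{b\delta},\qquad \mathcal K_k=\sum_{|I|\le k}\|\Theta_IY^If\|,\tag{6.5}$$
where $b$ is a large absolute constant. Let $\eta=(540+2b)\delta$, and take $\delta$ so small that $41\eta\le\beta$. For $|I|=k$,
$$\tau^{-\eta}W^{a_k}\lesssim\Theta_I\lesssim W^{a_k},\qquad \|W^{a_k-1}Y^If\|\lesssim\langle t\rangle^\eta\mathcal K_k.\tag{6.6}$$

High derivatives of the metric enter only through
$$\mathcal D(t)=\|\mathcal H_N/\tau\|_{L^2},\qquad \mathcal M(t)=1+\int_0^t\langle t'\rangle^{-1/2}\mathcal D\,dt'.$$
By (5.1), $\mathcal D\lesssim\varepsilon\langle t\rangle^\delta$ and $\mathcal M\lesssim\langle t\rangle^{1/2+\delta}$.

**Proposition 8.** *For $k\le14$, $\mathcal K_k\lesssim\varepsilon^2\langle t\rangle^{2k\eta}$. For $k\le N$, $\mathcal K_k\lesssim\varepsilon^2\langle t\rangle^{2k\eta}\mathcal M$.*

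*Proof.* Let $|I|=k$. By Lemmas 2 and 7 and (3.1),
$$DY^If=\sum_{j,Y'}c_{Y_j}^{Y'}\,Y_1\cdots Y_{j-1}Y'Y_{j+1}\cdots Y_kf+\mathcal R_I,$$
where
$$|\mathcal R_I|\lesssim\sum_{|J|+|J'|\le k}|Q(Y^Jf,Y^{J'}f)|+\sum_{1\le|J|<k}\big(\tau^{-1}+W^2\mathcal H_{k+1-|J|}\big)|Y^Jf|.$$

Let $\mathcal G=\sum_{|I|=k}(v^0\Theta_IY^If)^2$. By Lemma 7, the top-order sum contributes at most $C\delta\Lambda\mathcal G$ to $D\mathcal G$. By (6.2) and (6.3), $D\log(v^0\Theta_I)\le(C-b/4)\delta\Lambda$. Both constants $C$ are absolute. We fix $b$ so that the sum of these contributions is nonpositive.

The geodesic flow preserves $\sqrt{|g|}\,dt\,dx\,d\mu$. Hence
$$\frac d{dt}\iint\mathcal G\,(1+E^0)\sqrt{|g|}\,dv\,dx=\iint D\mathcal G\,\sqrt{|g|}\,dv\,dx .$$
It follows that $\mathcal K_k\lesssim\varepsilon^2+\sum_{|I|\le k}\int_0^t\|W^{a_{|I|}}\mathcal R_I\|\,dt'$.

*Collision terms.* Lemma 3 produces one factor with weight $W^{a_k}$ and one with weight at most $W^{254}$. If the second has at most $17$ derivatives, apply Lemma 4 to it. Otherwise $k\ge18$, and the first has at most two derivatives. In that case apply Lemma 4 to the first, noting that $a_k+5\le a_5-1$. In both cases (6.6) and (BA) give the integrable bound
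$$\langle t\rangle^{-2+2\eta}\mathcal K_N^2\le\varepsilon^2\langle t\rangle^{-4/3+2\eta}.$$

*Lower-order commutator terms.* The terms with coefficient $\tau^{-1}$, or with $k+1-|J|\le14$, have norm $\lesssim\langle t\rangle^{-1+2\eta}\mathcal K_{k-1}$ by (5.2) and (6.6). In the remaining terms $k\ge15$ and $|J|\le6$. Lemma 4 bounds them by $C\langle t\rangle^{-1/2+\eta}\mathcal D\,\mathcal K_9$.

Induction on $k$ completes the proof. ∎

## 7. The energy–momentum tensor

Write $\|\phi\|_{(k)}=\|\Xi^{10}|\phi|_k\|_{L^2}$.

**Proposition 9.** *Let $|I|\le N$.*

**(a)** $\|T\|_{(N)}\lesssim\varepsilon^2\langle t\rangle^{-3/2+\beta}\mathcal M$. *The tensor $\hat T_I$ is a constant-coefficient combination of the $Z^JT^{\mu\nu}$ with $|J|\le N$, plus a remainder with $\|\cdot\|_{(0)}\lesssim\varepsilon^2\langle t\rangle^{-2+2\beta}$.*

**(b)** *Componentwise, $(S+3)Z^IT=\partial_\mu A_I^\mu+B_I$, where*
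$$\|A_I\|_{(N-|I|)}+\langle t\rangle\|B_I\|_{(N-|I|)}\lesssim\varepsilon^2\langle t\rangle^{-1+2\beta}.$$

**(c)** $\|(\tau/\langle t\rangle)^3|T|_{19}\|_{L^2}\lesssim\varepsilon^2\langle t\rangle^{-3/2}$ *and* $|T|_{17}\lesssim\varepsilon^2\tau^{-3}$.

*Proof.* Let $n$ denote any of the moments $\int fv^\mu v^\nu d\mu$ and $\int f\,\mathsf j^{\mu\nu}v^\lambda d\mu$. By (3.1) and (3.2),
$$\Xi^{20}|n|_k\lesssim\tau^{-3/2}\sum_{|J|\le k}\|W^{45}\hat Z^Jf\|_* .$$
Proposition 8 and Lemma 4 then give
$$\|\Xi^{20}|n|_N\|_{L^2}\lesssim\varepsilon^2\langle t\rangle^{-3/2+\beta}\mathcal M,\qquad \Xi^{20}|n|_{10}\lesssim\varepsilon^2\langle t\rangle^{-3+\beta}.$$

Let $\phi$ be any of $O(h)n$, $x^\mu O(\partial h)n$ and $\langle t\rangle^{-1}x^\mu O(h)n$, with the factor $\langle t\rangle^{-1}$ left undifferentiated. Then $|\phi|_N\lesssim\Xi(\mathcal H_{10}|n|_N+\mathcal H_N|n|_{10})$. By (5.2) and the bounds on $\mathcal D$ and $\mathcal M$,
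$$\|\phi\|_{(N)}\lesssim\varepsilon^2\langle t\rangle^{-2+2\beta}.\tag{7.1}$$
Both $T$ and $\hat T$ have the form $n+O(h)n$. This proves (a).

For (b), put $A^{\mu\nu\lambda}=x^\mu T^{\nu\lambda}-x^\nu T^{\mu\lambda}$. Direct differentiation gives
$$(S+3)T^{\nu\lambda}=\partial_\mu A^{\mu\nu\lambda}+x^\nu\partial_\mu T^{\mu\lambda}.\tag{7.2}$$
The leading part of $A$ is the moment of $\mathsf j^{\mu\nu}v^\lambda$, so $A=n+xO(h)n$. Since $\nabla_\mu T^{\mu\lambda}=0$, the last term in (7.2) is $xO(\partial h)n$. Thus (7.1) proves (b) for $I=\emptyset$.

For general $I$, apply $Z^I$ to (7.2). The commutators $[Z,\partial]$ and $[Z,S]$ are constant-coefficient combinations of translations. So $A_I$ is a combination of the $Z^JA$ and $Z^JT$ with $|J|\le|I|$, and $B_I=Z^IB_\emptyset$.

For (c), the range $t\le1$ follows from (a) and Sobolev embedding. For $t\ge1$, let
$$\tilde T_I(t,y)=t^3(1+|y|)^3(Z^IT)(t,ty).$$
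Then $t\partial_t\tilde T_I$ is the same rescaling of $(S+3)Z^IT$. By (2.1), $t^j|\partial^j\phi|\lesssim\Xi^j|\phi|_j$. So (b) gives, for $j\le2$ and $|I|+j\le19$,
$$\|t\partial_t\tilde T_I\|_{H^j_y}\lesssim t^{3/2}\big(t^{-1}\|A_I\|_{(j+1)}+\|B_I\|_{(j)}\big)\lesssim\varepsilon^2t^{-1/2+2\beta}.$$
Integrating against $dt/t$ gives $\|\tilde T_I\|_{H^j_y}\lesssim\varepsilon^2$. The cases $j=0$ and $j=2$ prove (c). ∎

Part (c) improves the second bootstrap assumption.

## 8. Interior decay at top order

So far, the top-order bound in Proposition 9(a) is not integrable in time. To improve $\mathcal M$ we use the multiplier $S+1$. Its formal adjoint is $-(S+3)$, the operator controlled by Proposition 9(b).

**Proposition 10.** $\ \mathcal M(t)\lesssim\langle t\rangle^{1/4+\delta}$.

*Proof.* Let $\phi$ be a component of $h^1_I$, with $|I|\le N$. Put $\zeta=r^{-1}\partial_r(r\phi)$ and
$$\mathcal P_\phi(t)=\int\Big[\frac t2(\phi_t^2+|\nabla\phi|^2)+r\phi_t\zeta\Big]dx .$$
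Integration by parts gives the classical dilation identity
$$\mathcal P_\phi'=-\int\Box\phi\,(S+1)\phi\,dx=\int\big(H^{\mu\nu}\partial_\mu\partial_\nu\phi-G_I-\hat T_I\big)(S+1)\phi\,dx .\tag{8.1}$$

*Step 1: coercivity.* Let $\nabla_\perp$ be the angular gradient. Since $\int\phi_r^2dx=\int\zeta^2dx$,
$$\mathcal P_\phi\ge\frac12\int(t-r)(\phi_t^2+\zeta^2+|\nabla_\perp\phi|^2)\,dx .$$
By Hardy's inequality, the part $r>t$ is $O(\mathcal E_N^2)$.

In $L^2(\{r<t\})$ we have $\|\phi\|_{L^2}\le2\|(t-r)\zeta\|_{L^2}$, because
$$\int_0^t(r\phi)^2dr=2\int_0^t(t-r)\,r\phi\,\partial_r(r\phi)\,dr .$$
On the same ball, $\|\partial_r((t-r)\phi)\|_{L^2}=\|(t-r)\zeta-\phi\|_{L^2}$. So $(t-r)\zeta$ also controls $(t-r)\phi_r$.

For $r>t$, use $\langle t\rangle\tau^{-2}\rho^2U^2\le wU^2$. The contribution of $h^0$ to $\langle t\rangle\mathcal D^2$ is $O(\varepsilon^4)$. Altogether,
$$\langle t\rangle\mathcal D^2\le C\sum_\phi\mathcal P_\phi+C'\varepsilon^2\langle t\rangle^\delta.\tag{8.2}$$

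*Step 2: gravitational terms.* We have the identity
$$\begin{aligned}H^{\mu\nu}\partial_\mu\partial_\nu\phi\,(S+1)\phi={}&\partial_\mu\big[H^{\mu\nu}\partial_\nu\phi\,(S+1)\phi-\tfrac12x^\mu H(\partial\phi,\partial\phi)\big]\\&-\partial_\mu H^{\mu\nu}\partial_\nu\phi\,(S+1)\phi+\tfrac12(SH)(\partial\phi,\partial\phi).\end{aligned}$$
Also $|(S+1)\phi|\lesssim\tau|\bar\partial\phi|+\rho U\lesssim\tau U$. By (5.1) and (5.2), the boundary terms and the $SH$ term contribute $O(\varepsilon^3\langle t\rangle^{2\delta})$ to $\mathcal P_\phi$.

The product $\partial H\,\partial\phi$ obeys the bound (5.5), as $G_I$ does. These two terms contribute at most a constant times
$$\int_0^t\!\!\int\Big(\varepsilon\tau^\delta\rho^{-1}U|\bar\partial\phi|+\varepsilon\tau^{-1+\delta}U^2+\varepsilon^2\tau^{-2+\delta}U\Big)dx\,dt'\lesssim\varepsilon^3\langle t\rangle^{1/2+2\delta}.$$
For the first summand we used $\tau^\delta\rho^{-1}\lesssim\langle t\rangle^\delta(w')^{1/2}$, Cauchy–Schwarz and (5.1).

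*Step 3: matter terms.* The remainder in Proposition 9(a) contributes $O(\varepsilon^3\langle t\rangle^{3\beta})$. For a component $T_J=Z^JT$, Proposition 9(b) gives
$$T_J\,(S+1)\phi=\partial_\mu(x^\mu\phi T_J-\phi A_J^\mu)+A_J^\mu\partial_\mu\phi-\phi B_J .$$
Since $|\phi|\le\tau U\lesssim\langle t\rangle\Xi U$, the terms with $A_J$ and $B_J$ contribute $O(\varepsilon^3\langle t\rangle^{3\beta})$. Only the boundary term $t\int\phi T_J\,dx$ remains.

If $|J|\le19$, this term is $O(\varepsilon^3\langle t\rangle^{1/2+\delta})$ by Proposition 9(c).

If $|J|=20$, write $T_J=ZT_{J'}$. Integrate once more in time, and integrate $Z$ by parts. We have $|Z(t\phi)|+|t\phi|\lesssim\tau^2U$, so Proposition 9(c) gives
$$\Big|\int_0^t\!\!\int t'\phi\,ZT_{J'}\,dx\,dt'\Big|\lesssim\int_0^t\!\!\int\tau^2U|T|_{19}\,dx\,dt'+t\int\tau^2U|T|_{19}\,dx\lesssim\varepsilon^3\langle t\rangle^{3/2+\delta}.$$

*Step 4: conclusion.* Integrating (8.2) in time and using Steps 2 and 3,
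$$\int_0^t\langle t'\rangle\mathcal D^2dt'\lesssim\varepsilon^2\langle t\rangle^{3/2+2\delta}.$$
Cauchy–Schwarz on dyadic time intervals gives the bound on $\mathcal M$. ∎

By Propositions 8 and 10, $\mathcal K_N\lesssim\varepsilon^2\langle t\rangle^{1/4+2\beta}$. This improves the third bootstrap assumption. Since $w^{1/2}\lesssim\Xi$, Proposition 9(a) now gives
$$\|w^{1/2}\hat T_I\|_{L^2}\lesssim\varepsilon^2\langle t\rangle^{-5/4+2\beta}\qquad(|I|\le N).\tag{8.3}$$

## 9. Proof of the theorem

**The energy inequality.** Multiply $\tilde\Box\phi$ by $w\,\partial_t\phi$ and integrate, as in [LR]. The flat part yields the energy and the bulk term $\frac12|\bar\partial\phi|^2w'$. By (2.1), the errors are bounded by a constant times
$$\big(|\partial H|_{LL}+|\bar\partial H|+|H|_{LL}/\rho\big)|\partial\phi|^2w+\big(|\partial H|+|H|/\rho\big)|\bar\partial\phi||\partial\phi|\,w .$$
By Lemma 6, this is $\lesssim\varepsilon\tau^{-1}|\partial\phi|^2w+\varepsilon|\bar\partial\phi|^2w'$. Absorbing the last term, we get
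$$\mathcal E_k(t)^2\lesssim\varepsilon^4+\int_0^t\Big(\frac{\varepsilon\,\mathcal E_k^2}{\langle t'\rangle}+\mathcal E_k\sum_{|I|\le k}\|w^{1/2}(G_I+\hat T_I)\|_{L^2}\Big)dt'.\tag{9.1}$$

Call a term $G$ *negligible* if $\int_0^{t_*}\|w^{1/2}G\|_{L^2}dt\lesssim\varepsilon^2$. By (8.3), $\hat T_I$ is negligible. By (5.1), $\int\langle t\rangle^{-3/4}\mathcal A\,dt\lesssim\varepsilon$, and the following terms are negligible:
$$\varepsilon\tau^{-21/20}U,\qquad \varepsilon\tau^{-1+\delta}\rho^{-1}|\bar\partial h^1_J|,\qquad \varepsilon^2\tau^{-3+2\delta}(1+q_+)^{-1}.\tag{9.2}$$

We claim that for $|I|\le k$,
$$|G_I|\lesssim\varepsilon\tau^{-1}U_k+\varepsilon\tau^{-1}\langle t\rangle^{C\varepsilon}U_{k-1}+\text{negligible terms},\tag{9.3}$$
where $U_{-1}=0$. Outside $\mathcal W$, all of $G_I$ is negligible by (5.5). So we work in $\mathcal W$. From (2.6), for $|J|\le N$,
$$|\partial h^1_J|_{LL}\lesssim|\bar\partial h^1_J|+\varepsilon\tau^{-1+\delta}U+\varepsilon^2\tau^{-2+\delta}.\tag{9.4}$$

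*Semilinear terms.* By (5.2), the null forms, the cubic terms, and all terms containing $\partial h^0$ or $\partial^2h^0$ are bounded by the terms in (9.2).

Consider $P(\partial h_J,\partial h_{J'})$. If neither $J$ nor $J'$ is empty, (5.4) gives the second term of (9.3). Otherwise, by (2.4), what remains is
$$|\partial h|_{\mathcal{TU}}|\partial h^1_I|+|\partial h||\partial h^1_I|_{LL}.$$
The first summand is $\lesssim\varepsilon U_k/\tau$ by (5.4). The second is negligible by (9.4).

*Commutator terms.* By (2.1), these are bounded by
$$|H_J|_{LL}|\partial^2h^1_{J'}|+|H_J||\bar\partial\partial h^1_{J'}|,\qquad |J'|<k .$$
The second summand is negligible by (2.1) and (5.2). If $|J|\le10$, the first is $\lesssim\varepsilon U_k/\tau$ by (5.3). If $|J|>10$, use
$$|H_J|_{LL}\lesssim|h^1_J|_{LL}+\varepsilon^2/\tau+\varepsilon\tau^{-1+\delta}\rho U .$$
The last two summands produce $\varepsilon^2U_k/\tau$ and a negligible term. It remains to show that $\varepsilon\tau^{-1+\delta}\rho^{-2}|h^1_J|_{LL}$ is negligible in $\mathcal W$.

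Along each radial ray,
$$r|h^1_J|_{LL}\le\int_r^\infty r'|\partial h^1_J|_{LL}\,dr'.$$
Split the integral at $q=q_0:=t^{1/10}$ and apply Cauchy–Schwarz, using
$$\int_{q_0}^\infty\frac{dq}w\lesssim q_0^{-2\gamma},\qquad\int_{-q_0}^{q_0}\frac{dq}{w'}\lesssim q_0^{5/2},\qquad\int\rho^{-4}w\,dq<\infty .$$
With norms taken over the time-$t$ slice of $\mathcal W$, we obtain
$$\|w^{1/2}\rho^{-2}|h^1_J|_{LL}\|_{L^2}\lesssim t^{-\gamma/10}\mathcal E_N+t^{1/8}\|(w')^{1/2}|\partial h^1_J|_{LL}\|_{L^2}.$$
By (9.4), the last norm is $\lesssim\mathcal A+\varepsilon^2t^{-4/5}$. Multiply by $\varepsilon t^{-1+\delta}$. Since $\delta\le\gamma/20$, the time integral is $O(\varepsilon^2)$. This proves (9.3).

**Closing the bootstrap.** Insert (9.3) and (BA) into (9.1). For small $\varepsilon$ we have $\delta_{k-1}+C\varepsilon\le\delta_k$. Therefore
$$\mathcal E_k(t)^2\lesssim\varepsilon^3\langle t\rangle^{2\delta_k}.$$
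All three bounds in (BA) have now been strictly improved. By continuity, they hold throughout the maximal interval of existence.

They keep $\sup|h|$ small. By (6.4) and (6.6), they also bound $X_{10,10}$ on bounded time intervals. Proposition 5 shows that the solution is global. The decay estimates in the theorem are (5.2) and Proposition 9(c).

**Completeness.** The bounds on $D\log v^0$ and $D\log\psi$ in (6.2) and (6.3) used only that $v$ is future causal. They therefore hold along every future causal geodesic, with $v$ the frame components of its tangent $p$. Hence $v^0\psi^{1/4}$ is nonincreasing along the geodesic.

Since $\psi\ge\tau^{-2}$ and the coordinate speed is bounded, $p^0\sim v^0\le C\langle t\rangle^{1/2}$, with $C$ depending on the geodesic. So the geodesic extends to all $t$, and its affine length $\int^\infty dt/p^0$ is infinite. ∎
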